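\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cD}{\mathcal D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hX}{\widehat X}

\begin{document}
\title[Quasiconformal maps of $(2,5)$-distributions]
{Smoothness of quasiconformal maps of $(2,5)$-distributions
via abnormal extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rank $2$ distribution with growth vector $(2,3,5)$ defines a
Carnot--Carath\'eodory distance, which is unique up to local
bi-Lipschitz equivalence. We prove that every quasiconformal
homeomorphism between two such spaces is a $C^\infty$ diffeomorphism
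taking one distribution to the other. Hence Nurowski's conformal
structure, the Cartan quartic and the abnormal extremals are invariants
of the metric space. For the flat distribution we get a Liouville
theorem with group $G_2$. This settles the regularity conjecture for
quasiconformal maps in the case of the Cartan group, where earlier
results assumed Euclidean $C^1$ smoothness. The proof combines a
positivity property of brackets of length four with coordinates built
from broken abnormal curves.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the problem}
By a \emph{$(2,5)$-distribution} we mean a smooth rank $2$ distribution
$D$ on a $5$-manifold $M$ with small growth vector $(2,3,5)$ at every
point. E.~Cartan \cite{cartan} attached to $D$ a canonical connection
and a binary quartic, which vanishes identically only if $D$ is flat.
P.~Nurowski \cite{nur} extracted from this connection a conformal
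structure of signature $(3,2)$, and A.~Agrachev and I.~Zelenko
\cite{AZ} showed how to read both objects off the abnormal extremals.
All these constructions differentiate $D$ several times.

There is a much rougher object attached to $D$. An inner product on $D$
defines the Carnot--Carath\'eodory distance $d$, and a change of the
inner product changes $d$ by a locally bounded factor. The tangent cone
of $(M,d)$ at each point is the same nilpotent group, the Cartan group.
Can one nevertheless recover the geometry of $D$ from $d$, when $d$ is
known only up to quasiconformal equivalence?

Recall that an injective map $f$ of metric spaces is
\emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of
$[0,\infty)$, if $d(x,y)\le t\,d(x,z)$ implies
$d'(f(x),f(y))\le\eta(t)\,d'(f(x),f(z))$. We call a homeomorphism
\emph{quasiconformal} if it is quasisymmetric near each point. For our
spaces this is equivalent to local boundedness of the infinitesimal
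dilatation \cite{MM,HK,HKST}. Bi-Lipschitz maps are examples. In
ordinary coordinates such maps are a priori only H\"older continuous.

A Carnot group is called \emph{rigid} if its infinitesimal symmetries
(contact vector fields) form a finite-dimensional space. The
\emph{regularity conjecture}, stated by Kleiner, M\"uller and Xie
\cite{KMX}, says that quasiconformal maps between open subsets of a
rigid Carnot group are smooth. Smoothness is known for $C^2$ maps
(Ottazzi and Warhurst \cite{OW}) and for $C^1$ maps (Austin \cite{aus}
for the Cartan group, Lelmi \cite{lel} in general). Without such an
assumption it is known for groups with few automorphisms, by the work of
Pansu \cite{pansu} and of Le Donne, Ottazzi and Warhurst \cite{LOW}, and
for certain groups whose automorphisms preserve a splitting of the first
layer \cite{KMX,KMXflag}. On curved spaces there is the regularity
theory of $1$-quasiconformal maps \cite{CCLO}. The Cartan group falls
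outside these cases: every element of $GL(2,\R)$ is an automorphism of
it, so the differential of a map is subject to no algebraic constraint.
As far as we know, the question above has been open even for
bi-Lipschitz maps of this group. We answer it for all
$(2,5)$-distributions.

\subsection{The main constructions}
Let $\ff=\bigoplus_k\ff_k$ be the free Lie algebra generated by
$\ff_1=\R^2$ with basis $e_1,e_2$. Put $e_3=[e_1,e_2]$,
$e_4=[e_1,e_3]$, $e_5=[e_2,e_3]$. The \emph{Cartan group} $G$ has Lie
algebra $\fn=\ff_1\oplus\ff_2\oplus\ff_3$, with longer brackets set to
zero. We identify $G$ with $\fn=\R^5$ by exponential coordinates. The
left-invariant fields $\hX_1,\hX_2$ defined by $e_1,e_2$ span the flat
distribution. Its symmetry group is the real split group $G_2$.

The proof rests on three facts. First, a $2\times2$ matrix $A$ induces
an endomorphism $A_k$ of each $\ff_k$. The map
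$\xi^2\mapsto[\xi,[\xi,e_3]]$ identifies $S^2\R^2$ with $\ff_4$, and
\begin{equation}\label{A4}
A_4=\det A\cdot S^2A .
\end{equation}
If $A$ is the horizontal differential of a map, then the entries of
$A_4$ are divergences, because the map takes closed curves to closed
curves. By (\ref{A4}), some of these entries are squares multiplied by
$\det A$. This gives an energy inequality for $A$.

Second, every $(2,5)$-distribution agrees with the flat one up to an
error of weighted order four. Together with the energy inequality, this
lets us approximate a map by elements of $G_2$ so closely that the map
must preserve abnormal curves and their projective parameters.

Third, the abnormal curves of $G$ are the lines $y\exp(t\xi)$,
$\xi\in\ff_1$. If $\mu=\xi\wedge\xi'$, then
\begin{equation}\label{broken}
\exp\xi\,\exp\xi'=\Bigl(\xi+\xi',\ \frac\mu2,\
\frac{\mu}{12}(\xi-\xi')\Bigr).
\end{equation}
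So the ends of broken abnormal curves with two segments lie on the cone
\begin{equation}\label{cone}
q(x)=x_1x_5-x_2x_4+\tfrac23x_3^2=0,
\end{equation}
which is the Nurowski cone in the form found in \cite{nur,AZ}. We use
the curved versions of these cones to build coordinates in which the map
is visibly smooth.

\begin{theor}\label{th1}
Let $D$ and $D'$ be $(2,5)$-distributions on $M$ and $M'$. Every
quasiconformal homeomorphism $f:M\to M'$ is a $C^\infty$
diffeomorphism, and $f_*D=D'$.
\end{theor}

\begin{theor}\label{th2}
Every quasiconformal homeomorphism between connected open subsets of the
Cartan group is the restriction of an element of $G_2$. Every
quasiconformal homeomorphism of the whole group is a left translation
composed with an automorphism from $GL(2,\R)$.
\end{theor}

Section 2 contains the energy inequality and section 3 the approximation
by $G_2$. Abnormal extremals enter in section 4, and the theorems are
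proved in section 5.

Several ideas are borrowed. For the flat distribution, Proposition
\ref{pull} is an instance of the pullback theorem of \cite{KMX} applied
to Rumin's differential \cite{rum}; we give a direct proof that covers
curved distributions. The use of divergence expressions to prove a
Liouville theorem goes back to Reshetnyak \cite{resh}. Section 3 follows
the standard scheme of partial regularity theory, as in \cite{evans}.
Coordinates built from cones were used by Hawking, King and McCarthy
\cite{HKM} in Lorentzian geometry. Transporting translations by the map,
as in Lemma \ref{entire}, is the idea behind \cite{aus,lel}.

\subsection{The Cartan form as a metric invariant}
By Theorem \ref{th1}, everything known about the smooth equivalence of
$(2,5)$-distributions applies to their quasiconformal equivalence. With
\cite{cartan,nur} this gives the following.

\begin{cor}
{\rm(a)} Quasiconformal homeomorphisms preserve Nurowski's conformal
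structure, the Cartan quartic and the abnormal curves.

{\rm(b)} A point of $M$ has a neighborhood quasiconformally equivalent
to an open subset of the tangent cone if and only if the Cartan quartic
vanishes near this point.

{\rm(c)} If $M$ is connected, its quasiconformal homeomorphisms form a
Lie group of dimension at most $14$.
\end{cor}

\subsection{Other types of distributions}
In dimension at most four, a bracket generating distribution with
constant growth vector is the whole tangent bundle, or is contact,
even-contact or Engel. Each of these has a local normal form and many
non-smooth bi-Lipschitz maps. Thus five is the lowest dimension in which
statements like those above can hold. We do not prove the regularity
conjecture for general rigid Carnot groups. Our energy inequality
depends on the squares in (\ref{A4}), and for other groups a replacement
for them would be needed.

\section{The energy inequality}

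\subsection{Preliminaries}
Let $\Delta_\rho$ be the dilation of $G$ with weights $(1,1,2,3,3)$, and
put $U_\rho=\Delta_\rho\{|x|<1\}$, where $|\cdot|$ is the Euclidean
norm. We fix a large absolute integer $m$ and a large absolute radius
$R$.

We use the following classical facts \cite{cartan,CS}. The group $G$ is
an open cell in $G_2/P$. Here $P$ is the stabilizer of $0$, and $G_2/P$
is a quadric in $\R\mathrm P^6$ on which $G_2$ acts effectively by
projective maps. The complement of the cell is the section by the
tangent hyperplane at a point $\infty$. The Lie algebra
$\fg=\fg_{-3}\oplus\dots\oplus\fg_3$ of $G_2$ consists of polynomial
vector fields on $G$, and $(\Delta_\rho)_*=\rho^{-j}$ on $\fg_j$. We
have $P=GL(2,\R)\ltimes\exp(\fg_1\oplus\fg_2\oplus\fg_3)$, and
$GL(2,\R)$ is the stabilizer of $\infty$ in $P$. On a connected open
subset of $G$, every smooth symmetry of the flat distribution belongs to
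$G_2$, and every smooth infinitesimal symmetry belongs to $\fg$.

A distribution near the flat one has a unique frame $X_i=\hX_i+E_i$,
$i=1,2$, in which the $E_i$ are \emph{vertical}, that is, combinations
of $\partial_3,\partial_4,\partial_5$. We denote it by $D_E$, and we
write $d_E$ for the distance in which this frame is orthonormal. If $E$
is small in $C^m$, the ball-box theorem gives, with uniform constants on
bounded sets,
\begin{equation}\label{bb}
c|y-y'|\le d_E(y,y')\le C|y-y'|^{1/3}.
\end{equation}
Define $E^\rho$ by $D_{E^\rho}=\Delta_\rho^{-1}D_E$. We call $E$, or
$D_E$, \emph{$\ve$-flat} if
\[
\|E^\rho\|_{C^m(U_R)}\le\ve\rho^4\qquad\text{for all }0<\rho\le1 .
\]
The Cartan connection provides \emph{normal charts} $N_u$, indexed by
the points $u$ of the Cartan bundle. After rescaling, $D$ is $\ve$-flat
in these charts with $\ve$ as small as we wish. The precise statement is
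Lemma \ref{normal} in the Appendix.

Finally we recall the analytic properties of an $\eta$-quasisymmetric
homeomorphism $f$ between open sets with orthonormal frames $X_i$ and
$X'_j$ \cite{pansu,MM,HK,HKST}. It has weak derivatives along $X_1,X_2$,
and
\begin{equation}\label{contact}
X_if=\sum_{j=1}^2A_{ji}\,X_j'\circ f
\end{equation}
with a matrix function $A\in L^{10}_{loc}$. At almost every point $f$ is
differentiable in the sense of Pansu, and its differential is the
automorphism of $G$ induced by $A$. This automorphism inherits the
quasisymmetry of $f$, so $|A|^2\le K|\det A|$ with $K=K(\eta)$. Its
Jacobian is $(\det A)^5$, so the sign of $\det A$ is almost everywhere
the local degree of $f$.

\subsection{Integrals over small loops}
Let $X=(X_1,X_2)$ be a frame of a $(2,5)$-distribution. A
\emph{horizontal form} $\beta$ is a pair of functions
$\beta_i=\beta(X_i)$. For $\nu\in\ff$ define $\beta_\nu$ by the identity
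\[
\nu(X_1+\beta_1\partial_z,\,X_2+\beta_2\partial_z)
=\nu(X)+\beta_\nu\partial_z
\]
of vector fields on $M\times\R$. For $\nu\in\ff_4$ and $x\in M$ there is
a unique $n_x(\nu)\in\fn$ such that the fields $\nu(X)$ and
$n_x(\nu)(X)$ coincide at $x$. Put
\[
\cD\beta(x)(\nu)=\beta_\nu(x)-\beta_{n_x(\nu)}(x).
\]
Then $\cD$ is a linear differential operator of order three with values
in $\ff_4^*$. Its coefficients depend smoothly on a finite jet of $X$.

For a control $u\in L^1([0,1],\R^2)$ let
$Z(u)=Z_1(u)+\dots+Z_4(u)$, $Z_k\in\ff_k$, be the logarithm of the end
of its trajectory in the free nilpotent group of step four. Each $Z_k$
is a continuous homogeneous polynomial of degree $k$ on $L^1$, and
$Z_k(Au)=A_kZ_k(u)$ for constant $A$. For any smooth fields
$Y=(Y_1,Y_2)$, a solution of $\dot\gamma=u_1Y_1+u_2Y_2$ with small
$\ell=\|u\|_{L^1}$ satisfies the Chen--Strichartz formula \cite{str}
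\begin{equation}\label{chen}
\gamma(1)=\exp\bigl(Z(u)(Y)\bigr)\gamma(0)+O(\ell^5).
\end{equation}

\begin{lemma}\label{loop}
Let $\beta$ be smooth. If $\gamma$ is a closed horizontal curve with
control $u$, based at $x$ and lying in a fixed compact set, then
\[
\int_\gamma\beta=\cD\beta(x)\bigl(Z_4(u)\bigr)+O(\ell^5).
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is small. Since $\gamma$ is closed,
(\ref{chen}) gives $Z(u)(X)(x)=O(\ell^5)$. This means that
$Z_1+Z_2+Z_3=-n_x(Z_4)+O(\ell^5)$, and in particular $Z=O(\ell^4)$. Now
apply (\ref{chen}) to the fields $X_i+\beta_i\partial_z$. The increment
of $z$ is $\int_\gamma\beta$, and it equals $\beta_Z(x)+O(\ell^5)$.
\end{proof}

For a map satisfying (\ref{contact}) put
$(f^*\beta)_i=\sum_j(\beta_j\circ f)A_{ji}$. Let $\cD'$ be the operator
of the frame $X'$.

\begin{prop}\label{pull}
Let $f$ be continuous and satisfy {\rm(\ref{contact})} with
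$A\in L^5_{loc}$. For every smooth horizontal form $\beta$ on the target
and every $\nu\in\ff_4$,
\begin{equation}\label{pullid}
\cD(f^*\beta)(\nu)=\bigl((\cD'\beta)\circ f\bigr)(A_4\nu)
\end{equation}
in the sense of distributions.
\end{prop}

\begin{proof}
The statement is local. Choose a piecewise constant control $u$ with
$Z(u)=\nu$ such that $Z_{\le3}=Z_1+Z_2+Z_3$, restricted to the controls
that are constant on the same intervals, is a submersion at $u$. To get
one, take any piecewise constant control with $Z=\nu$, and append a
control at which $Z_{\le3}$ is a submersion, followed by its reverse.

Use the coordinates $n\mapsto\exp(n(X))x$, $n\in\fn$, near $x$. By
(\ref{chen}), the end of the trajectory from $x$ with control $\ve u'$
has coordinates $Z_{\le3}(\ve u')+O(\ve^4)$. After applying
$\Delta_\ve^{-1}$ we get a smooth function of $(x,\ve,u')$, equal to
$Z_{\le3}(u')$ at $\ve=0$. The implicit function theorem now gives
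piecewise constant controls $u_{x,\ve}$, smooth in $(x,\ve)$ and with
$u_{x,0}=u$, such that the trajectory $\Gamma_{x,\ve}$ of
$\ve u_{x,\ve}$ from $x$ is closed.

Put $T_\ve\theta(x)=\int_{\Gamma_{x,\ve}}\theta$. For each $t$, the map
$x\mapsto\Gamma_{x,\ve}(t)$ is a diffeomorphism that depends smoothly on
$\ve$ and is the identity at $\ve=0$. Hence, for a test function $\chi$,
the adjoint $T_\ve^*\chi$ is smooth in $(x,\ve)$ and supported in a
fixed compact set. Lemma \ref{loop} gives
$T_\ve\theta=\ve^4\cD\theta(\nu)+O(\ve^5)$ for all smooth $\theta$.
This determines the Taylor coefficients of $T_\ve^*\chi$ in $\ve$ up to
order four, and shows that $\ve^{-4}T^*_\ve\chi$ converges uniformly to
the adjoint of $\cD(\cdot)(\nu)$ applied to $\chi$. Therefore
$\ve^{-4}T_\ve\theta\to\cD\theta(\nu)$ as distributions for every
$\theta\in L^1_{loc}$. We apply this to $\theta=f^*\beta$.

Fix $\ve$. By smooth approximation and Fubini's theorem, for almost
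every $x$ the curve $f\circ\Gamma_{x,\ve}$ is absolutely continuous and
has control $\ve w_{x,\ve}$, where
$w_{x,\ve}(t)=A(\Gamma_{x,\ve}(t))u_{x,\ve}(t)$. This curve is closed,
so Lemma \ref{loop} in the target gives
\[
\ve^{-4}T_\ve(f^*\beta)(x)
=\cD'\beta(f(x))\bigl(Z_4(w_{x,\ve})\bigr)
+O\bigl(\ve\|w_{x,\ve}\|_{L^1}^5\bigr).
\]
As $\ve\to0$ we have $w_{x,\ve}(t)\to A(x)u(t)$ locally in
$L^5(dx\,dt)$. So the right side converges in $L^1_{loc}$ to the right
side of (\ref{pullid}).
\end{proof}

\subsection{The inequality}
Write $A=I+B$, and let $Q(B)$ be the part of the polynomial
$B\mapsto(I+B)_4$ of degree at least two.

\begin{lemma}\label{positive}
For every $K$ there are $c>0$ and a linear functional $l$ on
$\mathrm{End}\,\ff_4$ such that
\[
l(Q(B))\ge c\bigl(|B|^2+|B|^4\bigr)\qquad
\text{whenever }|A|^2\le K\det A .
\]
\end{lemma}

\begin{proof}
By (\ref{A4}), each function $\det A\,\langle A\xi,\xi'\rangle^2$ is
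linear in $A_4$. Hence the functions
\begin{align*}
\Phi_1&=\det A\,\bigl(A_{12}^2+A_{21}^2
+(A_{11}+A_{12}-A_{21}-A_{22})^2\bigr),\\
\Phi_2&=\det A\,A_{11}^2-1-3B_{11}-B_{22},
\end{align*}
which vanish to first order at $A=I$, are linear in $Q(B)$. On the
closed cone $|A|^2\le K\det A$ we have $\Phi_1\ge0$, with equality only
for scalar $A$. Also
\[
\Phi_2(\lambda I)=(\lambda-1)^2(\lambda^2+2\lambda+3).
\]
Take $\Phi_2+\Lambda\Phi_1$ with $\Lambda$ large. The Hessian of
$\Phi_1$ at $I$ is nonnegative with kernel the scalar matrices, on which
the Hessian of $\Phi_2$ is positive. This gives the estimate near $I$.
The quartic form $\det A\,A_{11}^2+\Phi_1$ is positive on the cone away
from $0$, which gives the estimate for large $A$. On the remaining
compact part of the cone, $\Phi_2>0$ wherever $\Phi_1=0$.
\end{proof}

Call a triple $(f,E,E')$ \emph{$K$-admissible} if $E$ and $E'$ are
defined on $U_3$, the map $f:U_1\to U_2$ is continuous, (\ref{contact})
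holds for the frames $\hX_i+E_i$ and $\hX_j+E_j'$, and
\[
A\in L^5_{loc},\qquad |A|^2\le K\det A\quad\text{almost everywhere.}
\]
For such a triple put
\[
v=f-\id,\qquad \delta=\|E\|_{C^m(U_3)}+\|E'\|_{C^m(U_3)}.
\]
Since the $E_i$ are vertical, $B_{ji}=X_iv^j$ for $i,j\in\{1,2\}$.

\begin{prop}\label{energy}
For every $K$ there are $\delta_0,C>0$ such that each $K$-admissible
triple with $\delta\le\delta_0$ satisfies
\[
\int_{U_{1/2}}|B|^2\le C\Bigl(\int_{U_1}|v|^2+\delta^2\Bigr).
\]
\end{prop}

\begin{proof}
We write $a\equiv b$ if $a-b=\sum_{|\alpha|\le k}\partial^\alpha r_\alpha$
as distributions, where
\begin{equation}\label{rem}
|r_\alpha|\le C(|v|+\delta)(|v|+|B|+\delta)
\end{equation}
and $k$ and $C$ are absolute constants. The relation is preserved by
differential operators of fixed order with polynomial coefficients.
Since $E\,\partial v=\partial(Ev)-(\partial E)v$, we have
$X_iv\equiv\hX_iv$. In particular $B\equiv B^0$, where
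$B^0_{ji}=\hX_iv^j$.

Expanding (\ref{contact}) by Taylor's formula gives
\begin{equation}\label{expand}
X_iv-\partial_v\hX_i-\sum_jB_{ji}\hX_j+E_i-E_i'
=O\bigl((|v|+\delta)(|v|+|B|)\bigr).
\end{equation}
Regard $v$ as a vector field and put
$L_iv=[\hX_i,v]-\sum_jB^0_{ji}\hX_j$. This field is vertical, and $Lv=0$
is the equation of infinitesimal symmetries of the flat distribution. By
(\ref{expand}),
\begin{equation}\label{lin}
Lv+E-E'\equiv0 .
\end{equation}

Next we expand (\ref{pullid}). Let $\cD_E$ be the operator of the frame
$\hX_i+E_i$, and let $\dot\cD_E$ be its part linear in $E$. For each
$\omega\in\ff_4^*$ there is a polynomial form $\beta$ with
$\cD_0\beta=\omega$. Indeed, the generators of the free nilpotent group
of step four are obtained from the $\hX_i$ by adding polynomial
$\ff_4$-components, and we apply $\omega$ to these components. Now
\[
f^*\beta=\beta+\partial_v\beta+\beta B+O\bigl(|v|^2+|v||B|\bigr),
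\]
where $\partial_v$ acts on the functions $\beta_i$ and $\beta$ is viewed
as a row. So the left side of (\ref{pullid}) is equivalent to
\[
\omega(\nu)+\dot\cD_E\beta(\nu)+\cD_0(\partial_v\beta+\beta B^0)(\nu).
\]
Let $\dot B^0_4$ be the action of $B^0$ on $\ff_4$ by derivations. The
function $\cD_{E'}\beta-\omega$ is $O(\delta)$ in $C^1$. So the right
side of (\ref{pullid}) is equivalent to
\[
\omega(\nu)+\omega(\dot B^0_4\nu)+\omega(Q(B)\nu)
+\dot\cD_{E'}\beta(\nu)+O(\delta|B|^4).
\]
Consequently
\begin{equation}\label{QT}
\omega(Q(B)\nu)+O(\delta|B|^4)\equiv T(v,E,E'),
\end{equation}
where $T$ is a linear differential operator with polynomial
coefficients. It is the linearization of the identity (\ref{pullid}) at
$f=\id$, $E=E'=0$.

We claim that $T(v,E,E')\equiv0$. Let $\tilde v$ and $\tilde E$ be
arbitrary smooth data. The diffeomorphism $\id+t\tilde v$ maps
$D_{t\tilde E}$ to a distribution $D_{E_t'}$, and by (\ref{expand})
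$E_t'=t(\tilde E+L\tilde v)+O(t^2)$. The identity (\ref{pullid}) holds
for every small $t$. Differentiating it at $t=0$, we get
$T(\tilde v,\tilde E,\tilde E+L\tilde v)=0$. This is an identity of
differential operators, so it holds for our $v$ as well. By linearity,
\[
T(v,E,E')=T(0,0,E'-E-Lv),
\]
and the claim follows from (\ref{lin}).

Since $\omega$ and $\nu$ are arbitrary, (\ref{QT}) now gives
$l(Q(B))+O(\delta|B|^4)\equiv0$ for the functional $l$ of Lemma
\ref{positive}. Test this against $\zeta^{2k}$, where $0\le\zeta\le1$ is
a cutoff supported in $U_1$ and equal to $1$ on $U_{1/2}$. We obtain
\[
c\int\zeta^{2k}\bigl(|B|^2+|B|^4\bigr)\le
C\int\zeta^k(|v|+\delta)(|v|+|B|+\delta)+C\delta\int\zeta^{2k}|B|^4 .
\]
For small $\delta$ the last term is absorbed by the left side. The
remaining term with $|B|$ is absorbed by Young's inequality.
\end{proof}

\section{Approximation by elements of $G_2$}

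\begin{lemma}\label{improve}
Given $K$ and $\tau>0$, there is $\ve_0>0$ with the following property.
If a $K$-admissible triple has $e=\|v\|_{L^2(U_1)}\le\ve_0$, then there
is $w\in\fg$ with $|w|\le C_0e$ and
\[
\|\exp(-w)\circ f-\id\|_{L^2(U_{1/4})}\le\tau e+\delta/\ve_0 .
\]
Here $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
If $\delta\ge\ve_0e$, take $w=0$. So if the lemma fails, it fails along
a sequence of triples with $e\to0$ and $\delta/e\to0$. By Proposition
\ref{energy} and (\ref{expand}), the functions $v/e$, $B/e$ and $X_iv/e$
are bounded in $L^2(U_{1/2})$. H\"ormander's subelliptic estimate
\cite{hor}, whose constants are uniform for frames $C^m$-close to the
flat one, bounds $v/e$ in $H^s(U_{1/4})$ for some $s>0$. Along a
subsequence, $v/e$ therefore converges to some $w_0$, weakly in
$L^2(U_{1/2})$ and strongly in $L^2(U_{1/4})$.

The remainders (\ref{rem}) are $O(e^2)$ in $L^1(U_{1/2})$. Dividing
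(\ref{lin}) by $e$, we get $Lw_0=0$ in the sense of distributions.
Averaging $w_0$ over small left translations with a smooth weight gives
smooth infinitesimal symmetries, which lie in $\fg$ and converge to
$w_0$ locally in $L^2$. Since $\fg$ has finite dimension, $w_0\in\fg$.
Also $|w_0|\le C_0$, because $\|w_0\|_{L^2(U_{1/2})}\le1$. Finally,
\[
\exp(-ew_0)\circ f-\id=v-ew_0+O(e|v|+e^2),
\]
and this is $o(e)$ in $L^2(U_{1/4})$, a contradiction.
\end{proof}

\begin{prop}\label{approx}
For every $\eta$ there are $\ve=\ve(\eta)>0$ and $C$ with the following
property. Let $E,E'$ be $\ve$-flat, and let $f:(U_2,d_E)\to(U_R,d_{E'})$
be $\eta$-quasisymmetric, with $f(0)=0$ and $|f-\id|\le\ve$. Then there
is $h\in P$, in a fixed small neighborhood of the identity, such that
\begin{equation}\label{campanato}
\frac1{|U_\rho|}\int_{U_\rho}|f-h|^2\le C\rho^9,\qquad0<\rho\le1 .
\end{equation}
Moreover, along $\rho=4^{-k}$ the maps $\Delta_\rho^{-1}f\Delta_\rho$
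converge uniformly on $U_1$ to an element of $GL(2,\R)$.
\end{prop}

\begin{proof}
Put $\theta=1/4$ and $S_k=\Delta_{\theta^k}$. For a small $\ve_1$, to be
chosen before $\ve$, we construct $h_k\in G_2$ with $h_0=\id$ such that
the maps $f_k=S_k^{-1}h_k^{-1}fS_k$ satisfy
\begin{equation}\label{ind}
\begin{gathered}
f_k(U_1)\subset U_2,\qquad
e_k:=\|f_k-\id\|_{L^2(U_1)}\le\ve_1\theta^{7k/2},\\
\mathrm{dist}(h_k,\id)\le C_1\ve_1\sum_{j<k}\theta^{j/2}.
\end{gathered}
\end{equation}
For $k=0$ this holds if $\ve\ll\ve_1$. Suppose it holds for some $k$.

\emph{The $k$-th triple.} Write $h_k^{-1}$ as an element $p_k\in P$ near
the identity, followed by the left translation by $h_k^{-1}(0)$. Then
$g_k=S_k^{-1}h_k^{-1}S_k$ is the map $S_k^{-1}p_kS_k$, followed by the
left translation by $f_k(0)\in U_2$. Conjugation by $S_k^{-1}$ fixes
$GL(2,\R)$ and contracts $\fg_1\oplus\fg_2\oplus\fg_3$, so
$S_k^{-1}p_kS_k$ stays near the identity. Hence $g_k^{-1}$ maps $U_3$
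into $U_R$, with uniform bounds on the derivatives of $g_k^{\pm1}$.

The map $f_k$ is horizontal from $S_k^{-1}D_E$ to
$g_k(S_k^{-1}D_{E'})$. Since $g_k$ preserves the flat distribution, both
are $C\ve\theta^{4k}$-close to it in $C^m(U_3)$. The map $f$ has degree
$1$, and $h_k$ is $C^1$-close to the identity. So $f_k$ and these two
distributions form a $K$-admissible triple, with $K$ depending only on
$\eta$ and with $\delta\le C\ve\theta^{4k}$.

The maps $f_k$ are also equicontinuous on $U_{1/2}$. Indeed, transport
$d_E$ and $d_{E'}$ to the $k$-th charts and divide them by $\theta^k$.
The resulting distances satisfy (\ref{bb}) on $U_2$. Given
$y,y'\in U_{1/2}$, compare them with a point of $U_1$ at a definite
distance from $y$. Quasisymmetry and the inclusion
$f_k(U_1)\subset U_2$ give
$|f_k(y)-f_k(y')|\le C\eta(C|y-y'|^{1/3})$.

\emph{The step.} Apply Lemma \ref{improve} with $\tau=\theta^{12}/2$ to
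get $w_k$, and put $h_{k+1}=h_kS_k\exp(w_k)S_k^{-1}$. Then
$f_{k+1}=\Delta_\theta^{-1}\exp(-w_k)f_k\Delta_\theta$. Rescaling
multiplies the $L^2$ norm by at most $\theta^{-8}$, since volume scales
with exponent $10$ and the largest weight is $3$. Hence
\[
e_{k+1}\le\theta^{-8}\bigl(\tau e_k+C\ve\theta^{4k}/\ve_0\bigr)
\le\ve_1\theta^{7(k+1)/2}
\]
when $\ve\ll\ve_1$. By equicontinuity, $\exp(-w_k)f_k$ is uniformly
close to the identity on $U_{1/4}$ if $\ve_1$ is small. So
$f_{k+1}(U_1)\subset U_2$. Finally,
$|(S_k)_*w_k|\le C\theta^{-3k}e_k\le C\ve_1\theta^{k/2}$, which gives
the bound on $h_{k+1}$. This completes the induction.

\emph{The limit.} The $h_k$ converge to some $h\in G_2$. Since
$h_k^{-1}(0)=S_kf_k(0)\to0$, we have $h\in P$. The distance from
$S_k^{-1}h_k^{-1}hS_k$ to the identity is at most
\[
C\sum_{j\ge k}\theta^{-3(j-k)}e_j\le C\theta^{7k/2}.
\]
Therefore $\|S_k^{-1}h^{-1}fS_k-\id\|_{L^2(U_1)}\le C\theta^{7k/2}$. As
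$S_k$ contracts Euclidean lengths by a factor at most $\theta^k$, this
gives (\ref{campanato}). By equicontinuity $f_k\to\id$ uniformly on
$U_1$, and $S_k^{-1}hS_k$ converges to the $GL(2,\R)$-component of $h$.
This proves the last assertion.
\end{proof}

\section{Abnormal extremals and smoothness}

\subsection{Preliminaries}
We recall some facts from \cite[subsections 1.2, 1.3, 2.2 and the
Appendix]{AZ} and \cite{zel}. The abnormal extremals of $D$ foliate
$\mathbb P(D^2)^\perp$. Their projections to $M$ are the \emph{abnormal
curves}, and exactly one of them passes through each point in each
direction of $D$. Every abnormal curve has a canonical projective
structure. The projective parameters solve a Schwarzian equation, so
each is determined by its $2$-jet.

Call an abnormal curve with a projective parameter a \emph{projective
curve}. The $2$-jets of projective curves form a manifold $\mathcal J$
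of dimension $8$, and the curves themselves correspond to the
trajectories of a smooth vector field on $\mathcal J$. For $D_E$,
coordinates on $\mathcal J$ are the point, the velocity $\xi\ne0$ of the
projection to the $(x_1,x_2)$-plane, and the scalar product $a$ of $\xi$
with the acceleration of that projection. The vector field depends
smoothly on a finite jet of $E$. Smooth equivalences take projective
curves to projective curves.

\subsection{A criterion for smoothness}
Let $f:M\to M'$ be quasiconformal. Call a pair of normal charts at $y$
and $f(y)$ \emph{$\eta$-good} if, in these charts, $D$, $D'$ and $f$
satisfy the assumptions of Proposition \ref{approx}.

\begin{prop}\label{smooth}
Let $W\subset M$ be open. Suppose that each $y\in W$ has an $\eta$-good
pair of charts $N_{u(y)}$, $N'_{u'(y)}$, with $u$ and $u'$ continuous in
$y$. Then on $W$ the map $f$ is a smooth local diffeomorphism taking $D$
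to $D'$.
\end{prop}

\begin{proof}
We work near a point of $W$, in fixed coordinates on $M$ and $M'$. Let
$h_y$ be given by Proposition \ref{approx}, and put
$F_y=N'_{u'(y)}h_yN_{u(y)}^{-1}$. These are smooth local diffeomorphisms
with uniformly bounded derivatives of order at most five, and
$F_y(y)=f(y)$.

\emph{Step 1: a pointwise estimate.} Let $\rho=d(y,y')$ be small. By the
ball-box theorem, $N_{u(y')}(U_\rho)\subset N_{u(y)}(U_{C\rho})$, and
the two sets have comparable volumes. By (\ref{campanato}) at $y$ and at
$y'$, the function $(F_y-F_{y'})\circ N_{u(y')}$ has root mean square
$O(\rho^{9/2})$ on $U_\rho$. It differs there by $O(\rho^5)$ from its
Taylor polynomial of degree four. After rescaling by $\Delta_\rho$, the
equivalence of norms on polynomials bounds its value at $0$. Thus
\begin{equation}\label{point}
|f(y')-F_y(y')|\le C\,d(y,y')^{9/2}.
\end{equation}

\emph{Step 2: $f$ takes projective curves to projective curves.} Let
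$\gamma$ be a projective curve in $W$, and put $c=f\circ\gamma$. By
(\ref{point}), uniformly in $t_0$,
\[
c(t)=F_{\gamma(t_0)}(\gamma(t))+O(|t-t_0|^{9/2}).
\]
By the converse of Taylor's theorem, $c$ is of class $C^4$ and has the
same $4$-jet at $t_0$ as $F_{\gamma(t_0)}\circ\gamma$.

Take $t_0=0$ and $y=\gamma(0)$, and work in the chart $N_{u(y)}$. Since
$h_y\in P$, the dilations by $\Delta_\rho^{-1}$ of both $D$ and
$F_y^{-1}D'$ are $O(\rho^4)$-close to the flat distribution in $C^m$.
Let $\tilde\gamma$ be the projective curve of $F_y^{-1}D'$ with the same
initial data $(0,\xi,a)$ as $\gamma$. The curves
$\Delta_\rho^{-1}\gamma(\rho t)$ and
$\Delta_\rho^{-1}\tilde\gamma(\rho t)$ have the same initial data
$(0,\xi,\rho a)$, and they solve equations that differ by $O(\rho^4)$.
So they differ by $O(\rho^4)$ for small fixed $|t|$, which gives
$\gamma(t)-\tilde\gamma(t)=O(t^5)$. Hence the $3$-jet of $c$ at $0$ is
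that of the projective curve $F_y\circ\tilde\gamma$ of $D'$.

The same holds at every $t_0$. So the $2$-jet of $c$ is a trajectory of
the vector field on the manifold $\mathcal J$ of $D'$, and $c$ is a
projective curve. In particular, $f$ maps each abnormal curve in $W$ to
an abnormal curve by a smooth map with nonzero derivative.

\emph{Step 3: coordinates in the flat model.} By (\ref{broken}), the map
$(\xi,\xi')\mapsto\exp\xi\exp\xi'$ is a diffeomorphism from
$\{\mu\ne0\}$ onto the part $x_3\ne0$ of the cone (\ref{cone}). At the
point $p=\exp\xi\exp\xi'$, the Campbell--Hausdorff formula gives
\[
\frac d{dt}\Big|_{t=0}q\bigl(p\exp(t\xi'')\bigr)
=-\frac\mu6\,\xi''\wedge\xi' .
\]
So the line $p\exp(t\xi'')$ is transversal to the cone when
$\xi''\wedge\xi'\neq0$. In that case the equation
\begin{equation}\label{incid}
y\exp\tilde\xi\,\exp\tilde\xi'=p\exp(t\xi'')
\end{equation}
in the five unknowns $(\tilde\xi,\tilde\xi',t)$ has the nondegenerate
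solution $(\xi,\xi',0)$ at $y=0$. It defines a smooth function $t(y)$
near $0$. The differential of $t$ at $0$ is a nonzero multiple of the
covector $b\mapsto(b^Rq)(p)$, where $b^R$ is the right-invariant field
of $b\in\fn$.

These covectors span $\fn^*$ as $p$ runs over any open piece of the
cone. Otherwise $b^Rq$ would vanish on that piece for some $b\ne0$, and
so would be divisible by the irreducible polynomial $q$. It has weighted
degree at most three, so it would vanish identically. Its terms
containing $x_4,x_5$ give $b_1=b_2=0$. Then the term
$\frac43b_3x_3$ gives $b_3=0$, and what remains is $x_1b_5-x_2b_4$. So
$b=0$, a contradiction. We can therefore fix five configurations
$(\xi_i,\xi_i',\xi_i'')$, lying well inside $U_1$, whose functions
$t_1,\dots,t_5$ are coordinates near $0$.

\emph{Step 4: conclusion.} Fix $x\in W$. By the last assertion of
Proposition \ref{approx}, we can rescale the charts at $x$ and $f(x)$,
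and compose the second with an element of $GL(2,\R)$, so that $f$ is as
close as we wish to the identity on $U_1$. We can also make $D$ and $D'$
as close as we wish to the flat distribution, and make $U_1$ lie in $W$.

Write equation (\ref{incid}) for $D$ as follows. Replace multiplication
by $\exp\tilde\xi$ with motion along the abnormal curve of initial
direction $\tilde\xi$ for length $|\tilde\xi|$, and likewise for
$\tilde\xi'$. Replace the $i$-th line with the abnormal curve $\gamma_i$
that has the same initial point, direction and constant speed. This is a
$C^1$-small perturbation of (\ref{incid}). For $y$ in a fixed
neighborhood of $0$, it has exactly one solution in a fixed neighborhood
of $(\xi_i,\xi_i',0)$. The resulting smooth functions $t_1,\dots,t_5$
are again coordinates near $0$.

By Step 2, $f(\gamma_i(t))=\gamma_i'(\varphi_i(t))$, where $\gamma_i'$
is an abnormal curve of $D'$ with the same constant speed,
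$\varphi_i(0)=0$, and $\varphi_i$ is smooth with nonzero derivative.
Abnormal curves of $D'$ in $U_2$ are $C^1$-close to lines, and $f$ is
close to the identity. So $\gamma_i'$ is $C^1$-close to the $i$-th line.
The same construction for $D'$ and the $\gamma_i'$ gives coordinates
$t_1',\dots,t_5'$ near $0$.

The map $f$ takes the broken abnormal curve from $y$ to
$\gamma_i(t_i(y))$ to a broken abnormal curve from $f(y)$ to
$\gamma_i'(\varphi_i(t_i(y)))$. For $y$ near $0$, the directions and
lengths of its segments are close to those of the $i$-th flat
configuration, for the reason just given. By uniqueness,
\[
t_i'(f(y))=\varphi_i(t_i(y)),\qquad i=1,\dots,5 .
\]
So $f$ is a smooth local diffeomorphism at $x$. It takes $D$ to $D'$ by
Step 2.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

It remains to find good charts at every point. We first treat the
possible limits of rescalings of $f$.

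\begin{lemma}\label{entire}
Every quasisymmetric homeomorphism $f:G\to G$ is the restriction of an
element of $G_2$.
\end{lemma}

\begin{proof}
For $b\in G$ put $\psi_b(y)=f^{-1}(b\,f(y))$. Left translations are
isometries, so all $\psi_b$ are $\eta$-quasisymmetric for one $\eta$.
They converge locally uniformly to the identity as $b\to0$. In the flat
model, left translations are normal charts with $E=0$. So for small $b$
the translations by $y$ and by $\psi_b(y)$ form an $\eta$-good pair for
$\psi_b$, for all $y\in U_1$. By Proposition \ref{smooth}, $\psi_b$ is a
smooth symmetry on $U_1$. Hence it coincides there with a unique element
$g(b)\in G_2$.

The map $b\mapsto g(b)$ is a local homomorphism. It is continuous,
because $U_1$ contains a projective frame of $\R\mathrm P^6$. Therefore
it is smooth. Now $f^{-1}(b\,f(0))=g(b)(0)$ shows that $f^{-1}$ is
smooth near $f(0)$. The same argument applies at every point, and also
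to $f^{-1}$ in place of $f$. So $f$ is a smooth symmetry of the flat
distribution, and it belongs to $G_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $x\in M$ and normal charts $N_u$ at $x$ and $N'_{u'}$ at $f(x)$. Let
$\rho_j\to0$, and let $\rho_j'$ be the distance from $f(x)$ to
$f(N_u(\rho_je_1))$. Consider the maps
\[
\Delta_{\rho_j'}^{-1}(N'_{u'})^{-1}fN_u\Delta_{\rho_j}.
\]
They fix $0$ and are uniformly quasisymmetric for the rescaled
distances, which converge locally uniformly to left-invariant
Carnot--Carath\'eodory distances on $G$. By the choice of $\rho_j'$ and
the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly
to a quasisymmetric embedding $f_\infty:G\to G$. It is proper and open,
hence onto.

By Lemma \ref{entire}, $f_\infty\in P$. So
$\Delta_\rho^{-1}f_\infty\Delta_\rho$ converges to some
$\alpha\in GL(2,\R)$ as $\rho\to0$. A diagonal argument gives
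arbitrarily small $\rho$ and $\rho'$ for which $f$, written in the
charts $N_u\Delta_\rho$ and $N'_{u'\alpha}\Delta_{\rho'}$, is
arbitrarily close to the identity on $\overline U_2$.

Choose smooth local sections $s$ and $s'$ of the Cartan bundles through
$u$ and $u'\alpha$. Consider the charts $N_{s(y)}\Delta_\rho$ and
$N'_{s'(f(y))}\Delta_{\rho'}$ for $y$ near $x$. On $U_3$, the distances
$d_E$ and $d_{E'}$ of these charts are uniformly comparable with
$d/\rho$ and $d'/\rho'$. So, whenever $f$ maps $U_2$ into $U_3$ in these
charts, it is $\eta$-quasisymmetric there with $\eta$ independent of
$y,\rho,\rho'$. By Lemma \ref{normal}, both distributions are
$\ve(\eta)$-flat if $\rho$ and $\rho'$ are small. Fix such $\rho,\rho'$
for which $f$ is within $\ve(\eta)/2$ of the identity when $y=x$. By
continuity, the pair of charts is $\eta$-good for all $y$ in a
neighborhood of $x$. Proposition \ref{smooth} completes the proof.
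\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Theorem \ref{th1} the map is a smooth symmetry, so it is the
restriction of some $g\in G_2$. If it maps $G$ onto $G$, compose it with
a translation so that $g\in P$. Then $g$ preserves the complement of the
cell, which is a quadratic cone with vertex $\infty$. Hence $g$ fixes
$\infty$, and $g\in GL(2,\R)$.
\end{proof}

\section{Appendix}

Here we construct the normal charts. Let $\pi:\mathcal G\to M$ be the
principal $P$-bundle of $D$, and let $\varpi$ be its regular normal
Cartan connection. The lowest nonzero homogeneous component of the
curvature function $\kappa$ is harmonic. The harmonic curvature is the
Cartan quartic, which has homogeneity four. So all components of
$\kappa$ have homogeneity at least four; see
\cite[sections 3.1 and 4.3]{CS}.

Identify $\fg_{-3}\oplus\fg_{-2}\oplus\fg_{-1}$ with $\fn=G$. For
$u\in\mathcal G$ and small $\xi\in\fn$, let $\sigma_u(\xi)$ be the image
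of $u$ under the time one flow of $\varpi^{-1}(\xi)$. Put
$N_u=\pi\circ\sigma_u$.

\begin{lemma}\label{normal}
The map $N_u$ is a chart centered at $\pi(u)$ and depends smoothly on
$u$. It satisfies $N_{u\alpha}=N_u\circ\alpha$ for $\alpha\in GL(2,\R)$.
For $u$ in a compact set and small $\rho$, the map
$N_{u\Delta_\rho}=N_u\Delta_\rho$ embeds $U_R$, and the preimage of $D$
under it is $C\rho^4$-flat. On any fixed bounded set, this preimage
converges to the flat distribution in $C^\infty$ as $\rho\to0$.
\end{lemma}

\begin{proof}
The first assertions follow from the definition and from the
equivariance of $\varpi$, which gives
$\sigma_{u\alpha}(\xi)=\sigma_u(\alpha\xi)\alpha$. Right translation by
$\Delta_\rho$ multiplies the component of $\kappa$ of homogeneity $j$ by
$\rho^j$. So for $\sigma=\sigma_{u\Delta_\rho}$ we have
$\kappa\circ\sigma=O(\rho^4)$ in $C^\infty$ on bounded sets.

By the structure equation, for $\xi,b\in\fn$ the function
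$V(t)=t\,(\sigma^*\varpi)_{t\xi}(b)$ solves
\[
\dot V=b-[\xi,V]+\kappa(\sigma(t\xi))(\xi,V),\qquad V(0)=0 .
\]
For $\kappa=0$ its solution gives the Maurer--Cartan form of $G$. Hence
$\sigma^*\varpi$ differs from that form by $O(\rho^4)$ in $C^\infty$.
The preimage of $D$ is the kernel of the components of $\sigma^*\varpi$
in $\fg_{-2}\oplus\fg_{-3}$, so it is $O(\rho^4)$-close to the flat
distribution. Applying this with $\rho\rho_1$ in place of $\rho$, for
all $\rho_1\le1$, shows that it is $C\rho^4$-flat.
\end{proof}

\end{document}
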